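# Good 2-Query Locally Testable Codes on Ramanujan Complexes

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that Ramanujan complexes of every dimension $d\ge 2$ carry good locally testable codes. More generally, consider a split simple group of rank $d\geq 2$ over a local field whose residue degree is a sufficiently large multiple of a constant depending on $d$. We define one equivariant sheaf on its affine building. On *every* finite quotient of the building, the $0$-cocycle code of this sheaf has constant rate and linear distance, and can be tested by reading the two ends of a random edge.

For $\mathrm{PGL}_{d+1}$, the sheaf supplies initial data for the tower paradigm of First and Kaufman. This answers the question left open in their work, unconditionally and already in dimension $2$.

The parity checks are sums over projective lines defined over a subfield of the residue field. The sub-buildings defined over that subfield provide the dependencies among the checks that make the code testable.

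## 1 Introduction

**Locally Testable Codes.** A code is *locally testable* (an LTC) if membership can be checked by reading a bounded number of random letters. Codewords must always pass, and any other word must fail with probability at least a constant times its relative distance from the code. That constant is the *soundness*. A family of codes is *good* if its rate and relative distance are bounded away from $0$.

**Codes on Ramanujan Complexes.** The standard high dimensional expanders are the Ramanujan complexes [LSV], which are finite quotients of the affine building of $\mathrm{PGL}_{d+1}$. They have long been expected to give good LTCs. Local-to-global theorems [KKL, EK, DDHR, FK22] reduce this to finding suitable codes on the links. These codes must be testable with a soundness that beats the second eigenvalue, and large enough to leave a global code of constant rate.

First and Kaufman [FK22] expressed this program in terms of sheaves. Their *tower paradigm* turns one sheaved complex satisfying three conditions into an infinite family of good $2$-query LTCs. They showed that any two of the conditions can be met and asked whether all three can [FK22, Question 11.3]. They also proposed conjectural examples on quotients of buildings.

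**Constructions on Other Complexes.** Good LTCs have so far been obtained by changing the complex. Dinur, Evra, Livne, Lubotzky and Mozes [DELLM] and Panteleev and Kalachev [PK] used square complexes. Good $2$-query LTCs were derived from these in [FK24], and the alphabet was reduced in [FL]. The recent good quantum LTCs [GJ, BLN, CHLT] use cubical complexes.

Dinur, Liu and Zhang [DLZ] placed Reed–Solomon codes on simplicial coset complexes. They proved testability for small degrees and constant rate for large degrees, but the two ranges do not meet. Li [Li] recently obtained both properties, on a new coset complex designed so that the code at each vertex is a tensor code.

In all these good LTCs, the code around a vertex is a tensor product. The links of an irreducible affine building are prescribed, and include sparse graphs such as projective planes. To our knowledge, no good LTCs were known on quotients of such a building of dimension at least $2$.

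### 1.1 Main Contributions

**Good LTCs on Quotients of Buildings.** We construct good $2$-query LTCs on all finite quotients of the building of a split simple group of rank at least $2$, provided the residue field is suitable (Theorem 2.1). No Ramanujan or congruence property of the quotient is used. The same sheaf gives linear LTCs of rate arbitrarily close to $1$ on the chambers (Theorem 2.4).

**Initial Data for The Tower Paradigm.** We answer the question of First and Kaufman affirmatively, in every dimension $d\ge2$ and every positive characteristic (Theorem 2.3). We also show that their proposed quotient sheaves cannot serve this purpose (Proposition 9.1).

### 1.2 Conceptual and Methodological Contributions

**Checks over a Subfield.** Let $\mathbb F_q$ be the residue field and $\mathbb F_s$ a subfield. Our expansion constants are inverse polynomial in $s$, whereas the second eigenvalues are $O(q^{-1/2})$. We take the idea of separating these two scales by a subfield from Li [Li], who uses the lifted codes of [GKS]. On a building the small code must also respect projective symmetries, as it does in [GJ] for products of trees. We obtain it as an eigenspace of a classical projective geometry code.

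**Sub-Buildings in Place of Tensor Products.** The main new step is an agreement theorem for codes of high rate on generalized polygons (Theorem 7.1). The edges of an $\mathbb F_s$-subpolygon can be summed from either side of the bipartition, and this gives a relation among the checks. We prove that these relations suffice for testability. The averaging over subpolygons is reminiscent of the averaging over apartments used in [LMM] for constant coefficients.

## 2 Overview of The Main Results

### 2.1 Expanding Sheaves on Quotients of Buildings

Let $K$ be a non-archimedean local field, of any characteristic, with residue field $\mathbb F_q$. Let $G$ be the group of $K$-points of a split adjoint simple group of rank $d\geq2$, for example $\mathrm{PGL}_{d+1}(K)$. Let $\mathcal B$ be its affine building.

A *finite quotient* of $\mathcal B$ is a finite simplicial complex $X=\Gamma\backslash\mathcal B$, where $\Gamma\le G$ acts freely on the nonempty faces and $\mathcal B\to X$ is a covering. A $G$-equivariant sheaf on $\mathcal B$ descends to every such $X$. The notions of expansion are recalled in §3.1.

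**Theorem 2.1.** *For every $d\ge2$ there are $C$ and $\ell_0$, and for every $\ell\ge\ell_0$ and $\varepsilon\in(0,1)$ there is $h_0$, such that the following holds. Let $p$ be a prime, $h\ge h_0$, $s=p^h$ and $q=s^\ell$. Then $\mathcal B$ carries a $G$-equivariant sheaf $\mathcal F$ of finite dimensional $\mathbb F_q$-vector spaces such that, on every finite quotient $X$, the spaces $\mathcal F(z)$ with $z\neq\emptyset$ are nonzero and:*

1. *For every nonempty face $z$, the pair $(X_z,\mathcal F_z)$ is an $s^{-C}$-coboundary expander in dimension $-1$ if $\dim z\le d-1$, and in dimension $0$ if $\dim z\le d-2$.*
2. *$(X,\mathcal F)$ is an $(s^{-C},s^{-C})$-cosystolic expander in dimension $0$.*
3. *$\dim \mathrm H^0(X,\mathcal F)-\dim \mathrm H^1(X,\mathcal F)\ge\frac{1-\varepsilon}{d+1}\dim C^0(X,\mathcal F)$.*

The group $\mathrm{PGL}_{d+1}(K)$ is transitive on vertices, so in that case all the spaces $\mathcal F(v)$ can be identified with one alphabet $\Sigma$. Parts (2) and (3) then read as follows.

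**Corollary 2.2.** *Let $q$ be as in Theorem 2.1. Let $X$ be any finite quotient of the building of $\mathrm{PGL}_{d+1}(K)$, for instance a Ramanujan complex of [LSV]. The code $Z^0(X,\mathcal F)\subseteq\Sigma^{X(0)}$ has rate at least $\frac{1-\varepsilon}{d+1}$ and relative distance at least $s^{-C}$. Comparing the two ends of a random edge is a $2$-query test with soundness $s^{-C}$. The alphabet does not depend on $X$.*

For the other groups, the alphabet depends on the type of the vertex. Padding to a common alphabet changes the parameters by factors independent of $X$.

### 2.2 Initial Data for The Tower Paradigm

Let $X$ be a strongly connected $d$-complex. Let $\mathcal F$ be a sheaf on $X$ over a finite field of characteristic $p$, nonzero on the faces of dimensions $0,1,2$ and of the same dimension at all vertices. The pair is *initial data* for the tower paradigm [FK22, Theorem 11.1 with $k=0$] if the following hold.

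* **(t1)** $X$ has an infinite tower of connected coverings, each Galois of degree $p$ over the previous one.
* **(t2)** The sheaved vertex links are $\varepsilon_0$-coboundary expanders in dimension $-1$ and $\varepsilon_0'$-coboundary expanders in dimension $0$. The sheaved edge links are $\varepsilon_1'$-coboundary expanders in dimension $-1$. The $1$-dimensional links have second eigenvalue at most
$$\tfrac1d\min\{\varepsilon_0/32,\ (\varepsilon'/1024)^2,\ 1\},\qquad\text{where }\varepsilon'=\min\{\tfrac32\varepsilon_0',3\varepsilon_1'\}.$$
* **(t3)** $\dim \mathrm H^0(X,\mathcal F)>\dim \mathrm H^1(X,\mathcal F)$.

**Theorem 2.3.** *For every prime $p$ and every $d\ge2$, there is initial data $(X,\mathcal F)$ in characteristic $p$ in which $X$ is a finite quotient of the building of $\mathrm{PGL}_{d+1}$.*

### 2.3 The Code in Explicit Terms

Let $I\le G$ be an Iwahori subgroup and $T$ a split maximal torus. Each of the $d+1$ simple affine roots gives a map $\phi_i$ from $\mathrm{SL}_2(\mathbb F_q)$ to the reductive quotient of a parahoric subgroup (§3.2). We use the same symbol for an arbitrary lift of $\phi_i(a)$ to $G$.

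We will choose a character $\chi:I\to T(\mathbb F_q)\to\mathbb F_q^\times$ that is trivial on $T(\mathbb F_s)$. Let $\mathcal R$ be a set of $s+1$ representatives for the left cosets of the upper triangular subgroup in $\mathrm{SL}_2(\mathbb F_s)$. The global sections of our sheaf are the functions $f:\Gamma\backslash G\to\mathbb F_q$ satisfying
$$f(gb)=\chi(b)f(g)\qquad(g\in G,\ b\in I),\tag{2.1}$$
$$\sum_{a\in\mathcal R}f(g\,\phi_i(a))=0\qquad(g\in G,\ 0\le i\le d).\tag{2.2}$$
A function satisfying (2.1) is a word of length $|\Gamma\backslash G/I|$ over $\mathbb F_q$. The equations (2.2) are parity checks of weight $s+1$.

**Theorem 2.4.** *In the setting of Theorem 2.1, this linear code has rate at least $1-\varepsilon$ and relative distance at least $s^{-C}$. Checking (2.2) for uniformly random $g\in\Gamma\backslash G$ and $i$ is a test with soundness $s^{-C}$.*

**Remark 2.5.** The subfield is essential to the proof, and our value of $h_0$ is very large. We do not treat prime residue fields or non-split groups.

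### 2.4 Organization of The Paper

Chapter 1 contains the preliminaries (Section 3), a local-to-global principle (Section 4) and the small code (Section 5). In Chapter 2 we define the sheaf and bound its rate (Section 6). We then prove expansion in rank $2$ (Section 7) and in all ranks (Section 8). Section 9 returns to the tower paradigm.

# Chapter 1. Foundations

## 3 Preliminaries

### 3.1 Complexes and Sheaves

We use the conventions of [FK22]. A *$d$-complex* is a pure $d$-dimensional simplicial complex. Its $d$-faces are *chambers* and its $(d-1)$-faces are *panels*. A *random $k$-face* of a finite $d$-complex is a uniform $k$-face of a uniform chamber, with its vertices in uniformly random order. The link of $z$ is denoted $X_z$.

A *sheaf* $\mathcal F$ assigns a vector space to each nonempty face, with compatible linear restriction maps $a\mapsto a|_{z'}$ from $\mathcal F(z)$ to $\mathcal F(z')$ for $z\subseteq z'$. An *augmented* sheaf is also defined on the empty face. The link $X_z$ carries the augmented sheaf $\mathcal F_z(x)=\mathcal F(x\cup z)$.

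Put $C^k(X,\mathcal F)=\prod_{z\in X(k)}\mathcal F(z)$, with the usual coboundary maps $d_k$, cocycles $Z^k$, coboundaries $B^k$ and cohomology $\mathrm H^k$. For a cochain $f$, let $\|f\|$ be the probability that $f$ is nonzero at a random face. Distances between cochains refer to this norm.

An augmented sheaf is a *$\delta$-coboundary expander in dimension $-1$* if $\|d_{-1}a\|\ge\delta$ for all nonzero $a\in\mathcal F(\emptyset)$. It is a *$\beta$-coboundary expander in dimension $0$* if $\|d_0f\|\ge\beta\operatorname{dist}(f,B^0)$ for all $f\in C^0$. A sheaf is a *$(\beta,\delta)$-cosystolic expander in dimension $0$* if $\|d_0f\|\ge\beta\operatorname{dist}(f,Z^0)$ for all $f\in C^0$, and $\|f\|\ge\delta$ for all nonzero $f\in Z^0$. These agree with the definitions in [FK22] when the spaces involved are nonzero.

We say that $\mathcal F(z)$ has *distance $\delta$* if each of its nonzero elements has nonzero restriction to at least a $\delta$-fraction of the chambers containing $z$. The restriction to a random face of any given dimension containing $z$ is then nonzero with probability at least $\delta$. In particular, if $z$ is not a chamber, $\mathcal F_z$ is a $\delta$-coboundary expander in dimension $-1$.

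### 3.2 Buildings

We use the following standard facts; see [Ti, AB], and [BCN] for the eigenvalues in (B4).

**(B1)** The type-preserving subgroup $G^0\le G$ is normal, has index $\omega\le d+1$, and is transitive on chambers. Fix a chamber $c_0$ in the apartment of $T$. Let $\alpha_0,\dots,\alpha_d$ be the roots underlying the corresponding simple affine roots. For $J\subsetneq\{0,\dots,d\}$, let $P_J$ be the stabilizer in $G^0$ of the face of $c_0$ whose types are those outside $J$. Write $I=P_\emptyset$ and $P_i=P_{\{i\}}$.

**(B2)** The group $P_J$ maps onto $M_J(\mathbb F_q)$, where $M_J$ is split reductive with maximal torus $T$ and simple roots $\{\alpha_j\}_{j\in J}$. For $J'\subseteq J$, the group $P_{J'}$ is the preimage of the standard parabolic subgroup with Levi quotient $M_{J'}$. In particular, $I$ is the preimage of the Borel subgroup and maps onto $T(\mathbb F_q)$. The link of the face stabilized by $P_J$ is the spherical building of $M_J(\mathbb F_q)$.

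**(B3)** There is a root homomorphism $\phi_i:\mathrm{SL}_2(\mathbb F_q)\to M_{\{i\}}(\mathbb F_q)$. It takes $\mathrm{diag}(u,u^{-1})$ to $\alpha_i^\vee(u)$, and the upper unitriangular matrices onto the root group of $\alpha_i$. We have $M_{\{i\}}(\mathbb F_q)=\phi_i(\mathrm{SL}_2(\mathbb F_q))\,T(\mathbb F_q)$ and
$$t\phi_i(a)t^{-1}=\phi_i(D_taD_t^{-1}),\qquad D_t=\mathrm{diag}(1,\alpha_i(t)^{-1}).$$
Since the group is adjoint, $\alpha_i:T(\mathbb F_q)\to\mathbb F_q^\times$ is onto. Hence $\phi_i$ is unique up to conjugation by $T(\mathbb F_q)$.

**(B4)** If $|J|=2$, the link is a generalized $n$-gon with $n\in\{2,3,4,6\}$. It is a connected $(q+1)$-regular bipartite graph of girth $2n$, with at most $4q^5$ vertices and at most $(q+1)^6$ edges. The eigenvalues of its random walk other than $\pm1$ have absolute value at most $2/\sqrt q$.

### 3.3 Mixing

Call a complex *$\lambda$-mixing* if, for a random edge $(u,v)$ and all nonnegative functions $\varphi,\psi$ on the vertices,
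$$\mathbb E[\varphi(u)\psi(v)]\le2\,\mathbb E[\varphi]\,\mathbb E[\psi]+\lambda\sqrt{\mathbb E[\varphi^2]\,\mathbb E[\psi^2]}.$$

**Lemma 3.1.** *If $q\ge16d^2$, then every finite quotient of $\mathcal B$, and each of its links of dimension at least $1$, is $(4d/\sqrt q)$-mixing.*

*Proof.* Functions can be pulled back along a covering, so we may replace $\Gamma$ by $\Gamma\cap G^0$. The complex in question is then $r$-partite for some $2\le r\le d+1$.

We use Oppenheim's theorem [Op]. If an $(r-1)$-complex and its links of positive dimension are connected, and its $1$-dimensional links have second eigenvalue at most $\mu<1/(r-1)$, then its graph has second eigenvalue at most $\mu/(1-(r-2)\mu)$. By (B4), this is at most $4/\sqrt q$.

Let $\varphi_i,\psi_j$ be functions on the vertices of two distinct types $i,j$, each of mean $0$ and mean square $1$. The Rayleigh quotient of $\varphi_i+\psi_j$ is $\mathbb E[\varphi_i\psi_j]/(r-1)$, where the expectation is over a random chamber. Hence $\mathbb E[\varphi_i\psi_j]\le4d/\sqrt q$.

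For general $\varphi,\psi\geq 0$, separate the means on each type and average over $i\ne j$. The means contribute at most $\frac r{r-1}\mathbb E[\varphi]\mathbb E[\psi]$. The Cauchy–Schwarz inequality bounds the rest. ∎

## 4 A Local-to-Global Principle in Dimension 0

We will pass from links to larger links several times, so we need bounds that do not depend on the degree. Bounds of this kind are due to Dikstein and Dinur [DD] for constant sheaves and to First and Kaufman [FK24] in general. We prove the case we need, using the penalized minimization of [DD].

**Proposition 4.1.** *Let $\mathcal F$ be a sheaf on a finite pure complex $Y$ of dimension at least $2$, and let $\beta,\delta\in(0,1]$. Suppose that:*

1. *$\mathcal F(e)$ has distance $\delta$ for every edge $e$;*
2. *$(Y_v,\mathcal F_v)$ is a $\beta$-coboundary expander in dimension $0$ for every vertex $v$;*
3. *$Y$ and all the $Y_v$ are $\lambda$-mixing, with $\lambda\le\beta\delta^2/200$.*

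*Then $\|d_0f\|\ge2^{-10}\beta\delta^2\operatorname{dist}(f,Z^0)$ for all $f\in C^0(Y,\mathcal F)$.*

*Proof.* We may assume $\|d_0f\|<2^{-10}\beta\delta^2$. Put $\gamma=\delta/16$ and choose $g\in C^0$ minimizing $\|d_0g\|+\gamma\|g-f\|$. Then $\zeta:=\|d_0g\|\le\|d_0f\|$ and $\|g-f\|\le\|d_0f\|/\gamma$. It suffices to show that $\zeta=0$.

Let $D$ be the support of $d_0g$, and let $(u,v,w)$ be a random triangle. Define
$$x(v)=\Pr[uv\in D\mid v],\qquad y(v)=\Pr[uw\in D\mid v],\qquad H=\{v:x(v)>\gamma\}.$$
Then $\mathbb E[x]=\zeta$ and $\Pr[v\in H]\le\zeta/\gamma$.

Fix $v$. The cochain $u\mapsto g(u)|_{uv}$ on $Y_v$ has coboundary of norm at most $y(v)$. By (2), some element of $\mathcal F(v)$ disagrees with it on a set of measure at most $y(v)/\beta$. Replacing $g(v)$ by that element cannot decrease the minimized quantity. The edges at $v$ have twice the measure of $v$, so $x(v)\le y(v)/\beta+\gamma/2$. Thus
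$$y(v)\ge\tfrac12\beta\,x(v)\qquad\text{for }v\in H.\tag{4.1}$$

If $(d_0g)(uv)$ has nonzero restriction to $uvw$, then another edge of $uvw$ lies in $D$. By (1) and symmetry, $\Pr[vu,vw\in D]\ge\delta\zeta/2$. Given $v$, this event has probability at most $x(v)$. If $v\notin H$, mixing in $Y_v$ improves the bound to $(2\gamma+\lambda)x(v)\le\delta x(v)/4$. Hence $\mathbb E[x1_H]\ge\delta\zeta/4$, and (4.1) gives
$$\Pr[v\in H,\ uw\in D]\ge\beta\delta\zeta/8.\tag{4.2}$$

For an upper bound, put $\eta(u)=\Pr[v\in H\mid u]$. By mixing in $Y_u$, the left side of (4.2) is at most $\mathbb E[2\eta x+\lambda\sqrt{\eta x}]$. Mixing in $Y$ and the Cauchy–Schwarz inequality give, respectively,
$$\mathbb E[\eta x]=\mathbb E[1_H(v)x(u)]\le\frac{2\zeta^2}\gamma+\frac{\lambda\zeta}{\sqrt\gamma},\qquad\mathbb E[\sqrt{\eta x}]\le\frac\zeta{\sqrt\gamma}.$$
Therefore
$$\frac{\beta\delta\zeta}8\le\frac{64\zeta^2}\delta+\frac{12\lambda\zeta}{\sqrt\delta}\le\frac{64\zeta^2}\delta+\frac{\beta\delta\zeta}{16}.$$
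Since $\zeta<2^{-10}\beta\delta^2$, this forces $\zeta=0$. ∎

**Lemma 4.2.** *Let $Y$ be a $(\delta/2)$-mixing complex, and suppose that $\mathcal F(v)$ has distance $\delta$ for every vertex $v$. Then every nonzero $f\in Z^0(Y,\mathcal F)$ has $\|f\|\ge\delta/4$, and is nonzero on at least a $\delta^2/4$-fraction of the chambers.*

*Proof.* If $f$ is nonzero on a chamber, it is nonzero at all its vertices. So both ends of a random edge lie in the support of $f$ with probability at least $\delta\|f\|$. By mixing, this probability is at most $2\|f\|^2+\delta\|f\|/2$. This proves the first claim. The second follows by applying the distance assumption once more. ∎

## 5 The Small Code

The purpose of this section is to construct the code that will sit on each panel. Let $s=p^h$ and $q=s^\ell$ with $\ell\ge2$.

Let $\mathcal U$ be the space of functions $\varphi:\mathbb F_q^2\to\mathbb F_q$ that vanish at $0$ and are invariant under scaling by $\mathbb F_s^\times$. For $x,y\in\mathbb F_q^2$, put
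$$S\varphi(x,y)=\varphi(x)+\sum_{t\in\mathbb F_s}\varphi(y+tx),$$
and let $\mathcal L=\{\varphi\in\mathcal U:S\varphi=0\}$. When $x,y$ are independent over $\mathbb F_s$, the quantity $S\varphi(x,y)$ is the sum of $\varphi$ over a line of $\mathbb P^{2\ell-1}(\mathbb F_s)$.

Let $\Theta$ be the cyclic group of characters $\theta:\mathbb F_q^\times/\mathbb F_s^\times\to\mathbb F_q^\times$. Define
$$\mathcal U_\theta=\{\varphi\in\mathcal U:\varphi(ux)=\theta(u)\varphi(x)\text{ for all }u\in\mathbb F_q^\times\},\qquad\mathcal L_\theta=\mathcal L\cap\mathcal U_\theta.$$
Scaling by $\mathbb F_q^\times$ preserves $\mathcal L$ and is diagonalizable over $\mathbb F_q$. Hence $\mathcal U=\bigoplus\mathcal U_\theta$ and $\mathcal L=\bigoplus\mathcal L_\theta$.

We regard $\mathcal L_\theta\subseteq\mathcal U_\theta$ as a code of length $q+1$, with coordinates indexed by $\mathbb P^1(\mathbb F_q)$. Its redundancy is $\xi(\theta)=1-\dim\mathcal L_\theta/(q+1)$.

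**Proposition 5.1.** *Put $m=2\ell$.*

1. *The average of $\xi(\theta)$ over $\Theta$ is at most $2\big(1-(2m)^{-m}\big)^{\lfloor h/m\rfloor}$.*
2. *Each $\mathcal L_\theta$ has relative distance at least $1/s$.*
3. *If $\mathcal L_\theta\ne0$, then every $\varphi\in\mathcal U_\theta$ satisfies*
$$\operatorname{dist}(\varphi,\mathcal L_\theta)\le4s^2\Pr[S\varphi(x,y)\ne0],$$
*where $(x,y)$ is a uniformly random $\mathbb F_q$-basis of $\mathbb F_q^2$.*

The dimension of $\mathcal L$ is classical [Ha], and we estimate it by a digit argument as in [GKS]. Part (3) follows the self-correction method of [BLR, KS].

*Proof.* (1) The average equals $1-\dim\mathcal L/\dim\mathcal U$. Identify $\mathbb F_q^2$ with $\mathbb F_s^m$. Then $\mathcal U$ has a basis consisting of the monomials $x_1^{e_1}\cdots x_m^{e_m}$ with $0\le e_i\le s-1$ whose degree is a positive multiple of $s-1$. There are $(s^m-1)/(s-1)\geq s^{m-1}$ of them.

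A monomial $\varphi$ of degree exactly $s-1$ lies in $\mathcal L$. Indeed, $\varphi(y+tx)$ is a polynomial in $t$ of degree at most $s-1$ in which $t^{s-1}$ has coefficient $\varphi(x)$, so its sum over $\mathbb F_s$ is $-\varphi(x)$.

Moreover, $\varphi\in\mathcal L$ if and only if $\varphi^p\in\mathcal L$. Taking the $p$-th power rotates the $h$ base-$p$ digits of every exponent. So a basis monomial lies in $\mathcal L$ whenever some rotation of it has degree less than $2(s-1)$.

Choose $\lfloor h/m\rfloor$ disjoint blocks of $m$ consecutive digit positions. Call a block *small* if, in each of $e_1,\dots,e_{m-1}$, its digits form a number less than $p^m/(2m)$. Rotate a small block to the top. Since $p^m\ge2m$, each of the first $m-1$ exponents becomes less than $s/m-1$. The degree is then less than $2(s-1)$.

For uniform $e_1,\dots,e_{m-1}$, the blocks are small independently, each with probability at least $(2m)^{-m}$. Each choice of $e_1,\dots,e_{m-1}$ allows at most two values of $e_m$. This proves (1).

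(2) Suppose $\varphi\in\mathcal L_\theta$ is nonzero at a point of $\mathbb P^{m-1}(\mathbb F_s)$. The lines through that point split the other points into sets of size $s$, and each set meets the support. So the support has density at least $1/s$. It is a union of fibers of the map to $\mathbb P^1(\mathbb F_q)$, and these have equal size.

(3) We have $S\varphi(0,y)=0$. For $u\in\mathbb F_q$, we have $S\varphi(x,ux)=\varphi(x)\big(1+\sum_t\theta(u+t)\big)$, where $\theta(0)=0$. The second factor vanishes because $\mathcal L_\theta\ne0$. It therefore suffices to prove the bound with $\rho=\Pr[S\varphi(x,y)\ne0]$ for uniform $x,y\in\mathbb F_q^2$. We may assume $\rho<1/(4s^2)$.

Put $A_x(y)=\sum_t\varphi(y+tx)$. Expanding the sums and using $s=0$ in $\mathbb F_q$, we get
$$\sum_tS\varphi(y+tx,w)=A_x(y)-A_x(w)+\sum_{t,u\in\mathbb F_s}\varphi(w+tx+uy),$$
and the last double sum equals $\sum_tS\varphi(y,w+tx)$. Thus, for each fixed $x$, we have $\Pr_{y,w}[A_x(y)\ne A_x(w)]\le2s\rho$. It follows that there is a unique value $\psi(x)$ with
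$$\Pr_y[\psi(x)\ne-A_x(y)]\le2s\rho<\tfrac12.$$
By uniqueness, $\psi\in\mathcal U_\theta$. If $\psi(x)\ne\varphi(x)$, then $S\varphi(x,y)\neq0$ for at least half of all $y$. Hence $\operatorname{dist}(\varphi,\psi)\le2\rho/(1-q^{-2})\le4s^2\rho$.

Finally, fix $x,x'$ and choose $y,y'$ uniformly. With probability at least $1-(2s(s+1)+s)\rho>0$, all the following hold:

* $\psi(x)=-A_x(y)$;
* $\psi(x'+tx)=-A_{x'+tx}(y'+ty)$ for all $t\in\mathbb F_s$;
* $S\varphi(y+ux,y'+ux')=0$ for all $u\in\mathbb F_s$.

For such $y,y'$, we get $S\psi(x,x')=-\sum_uS\varphi(y+ux,y'+ux')=0$. So $\psi\in\mathcal L_\theta$. ∎

# Chapter 2. Sheaves from Subfields

## 6 The Sheaf and Its Rate

Fix $\ell\geq 2$ and $\varepsilon\in(0,1)$. From now on, $h\geq 7$ is large enough that the bound in Proposition 5.1(1) is at most $\varepsilon/(2d+2)$. This defines $h_0$.

**Lemma 6.1.** *There is a character $\chi:T(\mathbb F_q)/T(\mathbb F_s)\to\mathbb F_q^\times$ such that the characters $\theta_i=\chi\circ\alpha_i^\vee$ satisfy $\sum_{i=0}^d\xi(\theta_i)\le\varepsilon$.*

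*Proof.* Choose $\chi$ uniformly. Then $\theta_i$ is uniform in a subgroup of $\Theta$. Taking $\chi=\theta\circ\alpha_i$ gives $\theta_i=\theta^2$, so this subgroup has index at most $2$. Hence $\mathbb E[\xi(\theta_i)]\le\varepsilon/(d+1)$. ∎

Fix such a $\chi$ and view it as a character of $I$. Note that every $\mathcal L_{\theta_i}$ is nonzero.

**Construction 6.2.** For a nonempty face $z$ of $\mathcal B$, put $G[z]=\{g\in G:z\subseteq gc_0\}$. Let $\mathcal A(z)$ be the space of functions $G[z]\to\mathbb F_q$ satisfying (2.1). Let $\mathcal F(z)$ be the subspace of those that satisfy (2.2) whenever $gP_i\subseteq G[z]$. The restriction maps are restrictions of functions, and $G$ acts by left translation.

By (2.1), the sum in (2.2) does not depend on $\mathcal R$ or on the lifts of the $\phi_i(a)$. By (B3), the set of checks does not depend on the choice of $\phi_i$.

The next lemma identifies the code on a panel.

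**Lemma 6.3.** *Let $f:gP_i\to\mathbb F_q$ satisfy (2.1), and let $e_1,e_2$ be the standard basis of $\mathbb F_q^2$. The formula $\varphi(ae_1)=f(g\phi_i(a))$, for $a\in\mathrm{SL}_2(\mathbb F_q)$, identifies the space of such $f$ with $\mathcal U_{\theta_i}$ and preserves Hamming weight. The function $f$ satisfies all the checks in $gP_i$ if and only if $\varphi\in\mathcal L_{\theta_i}$. In general,*
$$\operatorname{dist}(\varphi,\mathcal L_{\theta_i})\le4s^2\Pr_{g'\in gP_i}\Big[\sum_{a\in\mathcal R}f(g'\phi_i(a))\ne0\Big].$$

*Proof.* The stabilizer of $e_1$ is the upper unitriangular group, on whose image $\chi$ is trivial. Multiplying $a$ on the right by $\mathrm{diag}(u,u^{-1})$ multiplies $ae_1$ by $u$ and the value of $f$ by $\theta_i(u)$. This gives the identification.

Write $g'=g\phi_i(a_1)t$, modulo the kernel of $P_i\to M_{\{i\}}(\mathbb F_q)$. By (B3), we have $f(g'\phi_i(a))=\chi(t)\varphi(a_1D_tae_1)$. The vectors $ae_1$ with $a\in\mathcal R$ represent the points of $\mathbb P^1(\mathbb F_s)$. Hence
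$$\sum_{a\in\mathcal R}f(g'\phi_i(a))=\chi(t)\,S\varphi(a_1D_te_1,\ a_1D_te_2).$$
If $a_1$ and $t$ are uniform, then $g'$ is uniform, and $a_1D_t$ is uniform in $\mathrm{GL}_2(\mathbb F_q)$. Now apply Proposition 5.1(3). ∎

**Proposition 6.4.** *Let $X=\Gamma\backslash\mathcal B$ be a finite quotient and put $L=|\Gamma\backslash G/I|$. Then*
$$\dim \mathrm H^0(X,\mathcal F)-\dim \mathrm H^1(X,\mathcal F)\ge(1-\varepsilon)L\qquad\text{and}\qquad\dim C^0(X,\mathcal F)\le(d+1)L.$$
*Moreover, $\mathcal F(z)\neq0$ for every nonempty face $z$.*

*Proof.* We have $\mathcal A(z)=\bigoplus_{c\supseteq z}\mathcal A(c)$, where $c$ runs over chambers. The dimensions of the $\mathcal A(c)$ over all chambers of $X$ add up to $L$. This gives the second inequality.

It also shows that $\mathcal A$ is a direct sum of sheaves, each constant on the faces of one chamber and zero elsewhere. A simplex is contractible, so $\dim \mathrm H^0(X,\mathcal A)=L$ and $\mathrm H^1(X,\mathcal A)=0$. The long exact sequence gives
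$$\dim \mathrm H^0(X,\mathcal F)-\dim \mathrm H^1(X,\mathcal F)=L-\dim \mathrm H^0(X,\mathcal A/\mathcal F).$$

An element of $\mathcal A(v)$ lies in $\mathcal F(v)$ exactly when its restriction to every panel $\tau\ni v$ lies in $\mathcal F(\tau)$. So a global section of $\mathcal A/\mathcal F$ is determined by its values on the panels. By Lemma 6.3,
$$\dim \mathrm H^0(X,\mathcal A/\mathcal F)\le\sum_\tau\dim(\mathcal A/\mathcal F)(\tau)=\sum_{i=0}^d|\Gamma\backslash G/P_i|\,(q+1)\,\xi(\theta_i)\le\varepsilon L.$$

In particular, $\mathcal F$ has a nonzero global section. It is nonzero on some chamber, hence on all the faces of that chamber. The last claim follows because $G$ is transitive on chambers. ∎

We finish by describing the links. For a coset $gP_J$, let $\mathcal S(gP_J)$ be the space of functions on it satisfying (2.1), and (2.2) for $i\in J$. The cosets $g'P_{J'}\subseteq gP_J$, ordered by reverse inclusion, form a spherical building, and $\mathcal S$ is an augmented sheaf on it. We call this a *standard sheaf of rank $|J|$*.

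The vertex links of a standard sheaf are standard of rank $|J|-1$. If $|J|\ge2$, then $Z^0=B^0$. Indeed, compatible sections at the vertices glue to a function on $gP_J$, and each check is visible at some vertex.

By (B1), the set $G[z]$ meets each of the $\omega$ cosets of $G^0$ in a single coset $gP_J$, with $|J|=d-\dim z$. Therefore
$$\mathcal F_z\text{ is a direct sum of }\omega\text{ standard sheaves of rank }d-\dim z.\tag{6.1}$$

## 7 Coboundary Expansion on Generalized Polygons

This section proves the following theorem, on which the testability of our codes rests.

**Theorem 7.1.** *If $\ell\ge74$, then every standard sheaf of rank $2$ is an $s^{-72}$-coboundary expander in dimension $0$.*

Let $J=\{i,j\}$ and $M=M_J(\mathbb F_q)$. Let $B$ be the Borel subgroup of $M$, and let $Q_i,Q_j$ be the images of $P_i,P_j$. The polygon $\Delta$ has edge set $M/B$ and vertex set $V=M/Q_i\sqcup M/Q_j$.

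A $0$-cochain is a pair $f=(f_i,f_j)$ of functions on $M$ satisfying (2.1). The function $f_i$ satisfies the checks of type $i$, and $f_j$ satisfies those of type $j$. The coboundary is $c=f_i-f_j$. Let $D\subseteq M/B$ be its support, and let $\zeta$ be the density of $D$.

Put $N=(s+1)^6$ and $R=s^9$. Since $s\ge128$ and $\ell\ge74$,
$$R\ge80s^2N\qquad\text{and}\qquad q\ge256R^8.\tag{7.1}$$

### 7.1 Relations from Subpolygons

Give $M_J$ its split structure over $\mathbb F_s$, with $T$, $B$, $\phi_i$ and $\phi_j$ defined over $\mathbb F_s$. Put $M_0=M_J(\mathbb F_s)$ and $B_0=B\cap M_0$. The set $M_0/B_0$ consists of at most $N$ edges of $\Delta$, and $\chi$ is trivial on $B_0$.

**Lemma 7.2.** *For every $g\in M$, we have $\sum_{y\in M_0/B_0}c(gy)=0$.*

*Proof.* Partition $M_0/B_0$ according to the cosets of $Q_i\cap M_0$. Each part has the form $\{y\phi_i(a)B_0:a\in\mathcal R\}$. So $\sum_yf_i(gy)$ is a sum of checks of type $i$, and vanishes. The same holds for $f_j$. ∎

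### 7.2 The Density of Errors near a Vertex

Let $x_k(v)$ be the probability that the $(k+1)$-st edge of a simple random walk from $v$ lies in $D$. Thus $x_0(v)$ is the fraction of edges at $v$ that lie in $D$, and $x_k=W^kx_0$ for the walk operator $W$. The numbers $\mu_k=\max_vx_k(v)$ are non-increasing in $k$.

The function $x_0$ has mean $\zeta$ on each side of $\Delta$. By (B4),
$$\mu_7\le\zeta+(2/\sqrt q)^7\sqrt{|V|}\le\zeta+256/q.\tag{7.2}$$

For $0\le k\le n-1$, let $E_k(v)$ be the set of edges whose nearer end has distance $k$ from $v$. By the Bruhat decomposition, these sets are the orbits of the stabilizer of $v$ on the edges. Since the girth is $2n$, the edges of $E_k(v)$ correspond bijectively to the $(q+1)q^k$ non-backtracking walks of length $k+1$ from $v$. A random walk of that length is non-backtracking with probability $(1+1/q)^{-k}$. Hence
$$\frac{|D\cap E_k(v)|}{|E_k(v)|}\le(1+1/q)^k\,x_k(v).\tag{7.3}$$
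We will use this together with the inequality $(1+1/q)^6\le2$.

**Lemma 7.3.** *If $c\ne0$, then $\mu_0\ge1/(2N)$.*

*Proof.* After a translation, $c(1)\ne0$. Then $c(b)\ne0$ for all $b\in B$. By Lemma 7.2, for every $b\in B$ there is an edge $y\in M_0/B_0$, other than the base edge, with $by\in D$.

Fix any edge $y$ other than the base edge, and let $b\in B$ be uniform. Then $by$ is uniform in a Bruhat cell with $q^{k+1}$ edges, for some $0\le k\le n-1$. This cell is contained in $E_k(v)$ for one of the ends $v$ of the base edge. By (7.3),
$$\Pr_b[by\in D]\le(1+1/q)^{k+1}x_k(v)\le2\mu_0.$$
A union bound over $y$ gives $1\le2N\mu_0$. ∎

**Lemma 7.4.** *For every vertex $u$, the restriction of $c$ to the edges at $u$ is within relative distance $8s^2N\sum_{k=1}^5x_k(u)$ of the code $\mathcal S(u)$.*

*Proof.* By symmetry, take $u=Q_i$. Let $g\in Q_i$ be uniform. In the sum of Lemma 7.2, the terms belonging to edges at $u$ add up to $\sum_{a\in\mathcal R}c(g\phi_i(a))$. So this check can fail only if $gy\in D$ for some $y\in M_0/B_0$ not containing $u$.

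For each such $y$, the edge $gy$ is uniform in $E_k(u)$ for some $1\le k\le5$. By (7.3), the check fails with probability at most $2N\sum_{k=1}^5x_k(u)$. Now apply Lemma 6.3. ∎

### 7.3 Proof of Theorem 7.1

We show that $\operatorname{dist}(f,Z^0)\le R^8\zeta$. This is clear unless $0<\zeta\le R^{-8}$. In that range, we claim that changing $f$ at a single vertex can decrease $|D|$ by at least $R^{-7}(q+1)$.

By (7.1), (7.2) and Lemma 7.3,
$$\mu_7\le2R^{-8}<\mu_0R^{-7}.$$
Hence there is a least $r\in\{0,\dots,6\}$ with $\mu_{r+1}<\mu_r/R$. By minimality, $\mu_r\ge\mu_0R^{-6}\ge2R^{-7}$.

For a vertex $u$, change $f$ at $u$ so as to subtract from $c$ the nearest word of $\mathcal S(u)$. By Lemma 7.4, this decreases $|D|$ by at least $(q+1)\Phi(u)$, where
$$\Phi=x_0-8s^2N\sum_{k=1}^5x_k.$$
Choose $v$ with $x_r(v)=\mu_r$. Then
$$(W^r\Phi)(v)=x_r(v)-8s^2N\sum_{k=1}^5x_{r+k}(v)\ \ge\ \mu_r-\tfrac12R\,\mu_{r+1}\ \ge\ \tfrac12\mu_r\ \ge\ R^{-7}.$$
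The left side is an average of values of $\Phi$. So $\Phi(u)\ge R^{-7}$ for some $u$, which proves the claim.

Repeat this step until $D$ is empty. Initially $|D|=\zeta(q+1)|V|/2$, so at most $R^7\zeta|V|$ vertices are changed. Since $Z^0=B^0$ and $R^8=s^{72}$, the theorem follows. ∎

## 8 Expansion in All Ranks

Define
$$\delta_1=1/s,\qquad\delta_{r+1}=\delta_r^2/4,\qquad\delta=\delta_{d+1},$$
$$\beta_2=s^{-72},\qquad\beta_{r+1}=2^{-10}\delta^2\beta_r,\qquad\beta=\frac{\beta_d}{d+1},\qquad\kappa=2^{-10}\delta^2\beta.$$
The numbers $\delta$, $\beta$ and $\kappa$ are bounded below by a power of $1/s$ whose exponent depends only on $d$. In particular, the exponent does not depend on $\ell$. We may therefore choose $\ell_0=\ell_0(d)\ge74$ so that
$$4d/\sqrt q\le\beta\delta^2/200\qquad\text{whenever }\ell\ge\ell_0.$$
Lemma 3.1 then provides all the mixing required by Proposition 4.1 and Lemma 4.2.

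*Proof of Theorem 2.1.* By Lemma 6.3 and Proposition 5.1(2), the space $\mathcal S(gP_J)$ has distance $\delta_1$ when $|J|=1$. By Lemma 4.2 and induction, it has distance $\delta_r$ when $|J|=r\le d$.

A standard sheaf of rank $2$ is a $\beta_2$-coboundary expander in dimension $0$, by Theorem 7.1. By Proposition 4.1 and induction, one of rank $r$, with $2\leq r\le d$, is a $\beta_r$-coboundary expander in dimension $0$.

Passing to a direct sum of $\omega$ sheaves preserves distance. It divides coboundary expansion in dimension $0$ by at most $\omega$, since the summands can be corrected separately. By (6.1), part (1) follows, with constants $\delta$ and $\beta$. Moreover, each $\mathcal F(v)$ has distance $\delta_d$.

Now apply Proposition 4.1 and Lemma 4.2 to $X$ itself. They show that $(X,\mathcal F)$ is a $(\kappa,\delta)$-cosystolic expander in dimension $0$, which is part (2). Part (3) and the nonvanishing of the spaces $\mathcal F(z)$ follow from Proposition 6.4. ∎

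*Proof of Theorem 2.4.* The code is $\mathrm H^0(X,\mathcal F)\subseteq \mathrm H^0(X,\mathcal A)$, so its rate is at least $1-\varepsilon$ by Proposition 6.4. Each chamber carries $\omega$ coordinates. By Lemma 4.2, a nonzero codeword is nonzero on a $\delta$-fraction of the chambers. The relative distance is therefore at least $\delta/\omega$.

Let $f$ be a word that is rejected with probability $\rho$. Measure distances by the fraction of chambers on which two functions differ; this can only increase them. For $1\le r\le d$, let $\eta_r$ be the expected distance from $f|_z$ to $\mathcal F(z)$, for a random face $z$ of dimension $d-r$. Let $\eta_{d+1}$ be the distance from $f$ to the code. Lemma 6.3 gives $\eta_1\le4s^2\omega\rho$.

Fix $1\le r\le d$ and a face $z$ of dimension $d-r-1$, which may be empty. For each vertex $v$ of $X_z$, choose $g(v)\in\mathcal F(z\cup v)$ nearest to $f$. Let $\eta$ be the average of these distances.

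For a random edge $uv$ of $X_z$ and a random chamber containing it, $g(u)$ and $g(v)$ differ on that chamber with probability at most $2\eta$. The distance bound gives $\|d_0g\|\le2\eta/\delta$. So $g$ is within $2\eta/(\delta\kappa)$ of an element of $\mathcal F(z)$, or of a codeword if $z=\emptyset$. That element is within $3\eta/(\delta\kappa)$ of $f|_z$.

Averaging over $z$ gives $\eta_{r+1}\le3\eta_r/(\delta\kappa)$. Hence
$$\eta_{d+1}\le4s^2\omega\Big(\frac3{\delta\kappa}\Big)^d\rho,$$
which is at most $s^C\rho$ for a suitable $C=C(d)$. ∎

## 9 Initial Data for The Tower Paradigm

*Proof of Theorem 2.3.* Take $C$ from Theorem 2.1. Choose $\ell\ge\ell_0$ so large that $2s^{-\ell/2}\le2^{-20}s^{-2C}/d$ for all $s\ge2$. Take $\varepsilon=\frac12$, $h\ge h_0$, $q=p^{h\ell}$ and $G=\mathrm{PGL}_{d+1}(\mathbb F_q(\!(t)\!))$.

By [LSV], the building has a finite quotient $\Gamma\backslash\mathcal B$. The group $\Gamma$ is infinite, finitely generated and linear in characteristic $p$. By Platonov's theorem [We, Theorem 4.7], such a group has a finite-index subgroup $\Gamma_0$ that is residually a finite $p$-group. Hence there is an infinite chain $\Gamma_0>\Gamma_1>\cdots$ in which each term is normal of index $p$ in the previous one. So $X=\Gamma_0\backslash\mathcal B$ satisfies (t1).

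Let $\mathcal F$ be the sheaf of Theorem 2.1. Its spaces are nonzero, and have the same dimension at all vertices because $G$ is transitive on them. Condition (t2) holds with $\varepsilon_0=\varepsilon_0'=\varepsilon_1'=s^{-C}$, by Theorem 2.1(1), (B4) and the choice of $\ell$. Condition (t3) follows from Theorem 2.1(3). ∎

Restricting scalars to $\mathbb F_p$ preserves (t1)–(t3). For $p=2$, this gives an $\mathbb F_2$-sheaf and a tower of double coverings, which is the form sought in [FK22].

The candidates in [FK22, §12] are quotients $\mathcal G/\mathcal C$, where $\mathcal G$ is *locally constant*, meaning that all its restriction maps are isomorphisms. Their local expansion is obtained from the independence condition below, called (a1) there. We close by showing that this condition excludes constant rate.

**Proposition 9.1.** *Let $X$ be a connected $d$-complex, $d\geq2$, with connected vertex links. Let $\mathcal G$ be a locally constant sheaf of dimension $m$, and let $\mathcal C$ be a subsheaf vanishing on the vertices. Suppose that, for every vertex $v$, the preimages in $\mathcal G(v)$ of the spaces $\mathcal C(e)$, $e\ni v$, are linearly independent. Then $\dim \mathrm H^0(X,\mathcal G/\mathcal C)\le2m$, and the same bound holds for the pullback to any connected covering of $X$.*

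*Proof.* The hypotheses pass to connected coverings, so it suffices to treat $X$. Since $C^0(X,\mathcal C)=0$, the long exact sequence gives
$$\dim \mathrm H^0(X,\mathcal G/\mathcal C)\le\dim \mathrm H^0(X,\mathcal G)+\dim Z^1(X,\mathcal C).$$
The first term is at most $m$, because a global section of $\mathcal G$ is determined at one vertex.

Suppose that $c\in Z^1(X,\mathcal C)$ vanishes on one edge of a triangle, and let $v$ be the opposite vertex. The values of $c$ on the other two edges have the same preimage in $\mathcal G(v)$, up to sign. By independence, both vanish. Any two edges of $X$ are joined by a chain of triangles, so $c$ is determined by its value on one edge. The second term is therefore also at most $m$. ∎
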